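# The generalized Ramanujan conjecture and ellipticity of generic Langlands parameters over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a quasi-split reductive group over a global function field. We prove that a generic cuspidal automorphic representation of $G$ is tempered at every place, and that its Langlands parameters are elliptic. There is no restriction on the type of $G$, the characteristic or the ramification. The proof constructs a connection on the cohomology of shtukas.

## 1. Introduction

Let $K$ be the function field of a smooth projective geometrically connected curve $X$ over $k=\mathbb F_q$. Fix a prime $\ell\nmid q$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. Let $G$ be a quasi-split connected reductive group over $K$. Let $\pi$ be a cuspidal automorphic representation of $G$ with central character of finite order. Every cuspidal representation is a twist of such a $\pi$.

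V. Lafforgue [VL] attaches to $\pi$ one or more semisimple parameters $\sigma:\mathrm{Gal}(K^{\rm sep}/K)\to{}^LG$. A parameter is *elliptic* if it has no nonzero invariants in $\hat{\mathfrak g}_{\rm der}$. Equivalently, its image lies in no proper parabolic subgroup of ${}^LG$. For $GL_n$ this means irreducible.

**Theorem A.** *Suppose that $\pi_v$ is generic for at least one place $v$, and for every place where $G$ or $\pi$ is ramified. Then:*

1. *every parameter of $\pi$ is elliptic;*
2. *$\pi_v$ is tempered at every place $v$.*

The hypothesis holds whenever $\pi$ is globally generic. So (2) is the generalized Ramanujan conjecture over function fields. Part (1) is the generic case of the conjecture of Arthur and V. Lafforgue [VL, Conj. 12.7] that cuspidal parameters come from elliptic Arthur parameters.

**Corollary B.** *For such $\pi$, the partial $L$-function $L^S(s,\pi,\hat{\mathfrak g}_{\rm der})$ is holomorphic and nonzero at $s=1$. Moreover $\pi$ is not CAP: it is not nearly equivalent to a constituent of a representation induced from a cuspidal representation of a proper Levi subgroup.*

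The description of the cohomology of shtukas by Lafforgue and Zhu [LZ], which assumes ellipticity, also applies to all these parameters.

### Previous results

Both parts of Theorem A are due to Drinfeld for $GL_2$ and to L. Lafforgue [LL] for $GL_n$. Lomelí [Lo2, Lo3] proved (2) for globally generic representations of split classical groups and unitary groups, by transfer to $GL_n$. Sawin–Templier [ST] and Ciubotaru–Harris [CH] proved temperedness at unramified places under extra hypotheses. In [CH], one local component is assumed tempered. For the everywhere unramified theory, see [GLR].

The strongest general results are in three recent preprints of OpenAI, all for split groups.

- [O1] shows that cuspidal Hecke eigenvalues have Arthur's predicted shape. It deduces the unramified part of (2) for split adjoint simple groups, assuming only one generic unramified component.
- [O2] extends this to all places for globally generic representations of split adjoint exceptional groups.
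- [O3] constructs the Arthur $SL_2$, and explicitly does not assert ellipticity.

Part (2) settles the remaining quasi-split groups, including ${}^2E_6$ and the triality forms of $D_4$. As far as I know, part (1) was open for ramified representations of every exceptional group, split or not. The proof uses neither [O1] nor the classification of unitary representations. It does not treat representations that are non-generic at a ramified place.

### The idea

A non-elliptic parameter can be deformed to $\gamma\mapsto\exp(\deg(\gamma)a)\sigma(\gamma)$, where $a$ centralizes $\sigma$. We construct differential operators along this deformation that act on automorphic functions. They cannot act on a nonzero finite-dimensional space of cusp forms.

For $\mathbb G_m$ the operator is multiplication by the degree of a line bundle. In general it comes from integrating a degree two class over $X$. For the integral to make sense the class must vanish at the ramified places, and genericity gives exactly this.

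The class is Ginzburg's degree two generator of the derived Satake category. Commutator relations like that of Lemma 3.1 occur in [BZ, LW]. That Whittaker conditions kill this class is familiar from geometric Langlands theory [FR]. Section 8 adapts the argument of [O2] to quasi-split groups.

## 2. Setting

### 2.1. Reduction

In Sections 2–7, $G$ is quasi-split, semisimple and simply connected. Let $S$ be a nonempty finite set of places and $U=X\setminus S$. Assume that $G$ extends to a reductive group over $U$, that $\pi_y$ is $G(\mathcal O_y)$-spherical for $y\in U$, and that $\pi_v$ is generic for $v\in S$.

Let $K'$ be the splitting field of $G$, and $G_0$ the split form. Let $X'$ be the curve of $K'$, and $U',S'$ the preimages of $U,S$. Bars denote base change to $\bar k$. Let $\Gamma$ be the Weil group of $U$ and $\Gamma_0=\pi_1(\bar U)$.

**Theorem 2.1.** *There is a continuous semisimple parameter $\sigma:\Gamma\to{}^LG$ whose Frobenius traces are the Hecke eigenvalues of $\pi$, and such that $\hat{\mathfrak g}^{\sigma}=0$.*

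This implies Theorem A(1). For general $G$, restrict the forms in $\pi$ to $G_{\rm sc}(\mathbb A)$ and choose an irreducible cuspidal constituent $\pi'$. The restriction of $\pi_v$ is a finite sum of conjugates of $\pi'_v$ [Si]. So $\pi'_v$ is generic, or unramified, when $\pi_v$ is, and Satake parameters correspond. By Chebotarev's theorem, the action on $\hat{\mathfrak g}_{\rm der}$ of any parameter of $\pi$ is isomorphic to the one given by Theorem 2.1 for $\pi'$.

### 2.2. A Whittaker level structure

Fix a Borel subgroup $B=TN$ and a nontrivial character $\psi$ of $k$. Extend $G$ to a smooth group scheme $\mathcal G$ over $X$ that is parahoric at each $v\in S$, for a point in the apartment of $T$.

At $v\in S$ choose a uniformizer $\varpi\in K$ and put $\psi_v(a)=\psi(\mathrm{Tr}_{k_v/k}\mathrm{Res}_v\,a\,d\varpi)$. Then $\pi_v$ has a nonzero Whittaker functional for a character $\psi_v\circ\chi$. Here $\chi:N\to\mathbb G_a$ is defined over $K_v$, is linear and nonzero on each absolute simple root group, and is trivial on the other root groups. After conjugating by $T(K_v)$, we may assume $\chi$ is integral on the closure of $N$ in $\mathcal G$. Extend $d\chi$ by zero on the opposite Borel subalgebra.

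Let $J_v(n)=\ker(\mathcal G(\mathcal O_v)\to\mathcal G(\mathcal O_v/\varpi^n))$. Then $J_v(n)/J_v(2n)=\mathrm{Lie}\,\mathcal G\otimes\varpi^n\mathcal O_v/\varpi^{2n}$. Define a linear form on the product of these groups by
$$\lambda(Y)=\sum_{v\in S}\mathrm{Tr}_{k_v/k}\mathrm{Res}_v\big(d\chi(Y_v)\,\varpi^{-2n}d\varpi\big).$$
Let $\mathcal A$ be the space of compactly supported functions on $G(K)\backslash G(\mathbb A)$ that are invariant under $\prod_{y\in U}G(\mathcal O_y)$ and transform under $\prod_vJ_v(n)$ by $\psi\circ\lambda$.

**Lemma 2.2** (cf. [Ro]). *For all large $n$, $\pi$ has a nonzero vector in $\mathcal A$.*

*Proof.* Conjugate $J_v(n)$ by $2\rho^\vee(\varpi^{-n})$. The result factors as $N_nB_n^-$, where $N_n\subset N(K_v)$ and the groups $B^-_n$ shrink to $1$. Its character is $\psi_v\circ\chi$ on $N_n$ and is trivial on $B_n^-$.

Choose a vector on which the Whittaker functional is nonzero. For large $n$ it is fixed by $B_n^-$. Its isotypic projection is then its twisted average over $N_n$, on which the functional takes the same value. Finally, cusp forms have compact support by Harder's theorem. ∎

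**Lemma 2.3.** *The functions in $\mathcal A$ that are finite under the spherical Hecke algebra at a given $y\in U$ form a finite-dimensional space.*

*Proof.* Let $f$ be such a function, $P$ a maximal parabolic subgroup, and $t$ a strictly dominant element of the split center of its Levi subgroup over $K_y$. By the Satake isomorphism, the constant terms $f_P(t^mg)$, $m\in\mathbb Z$, satisfy a nontrivial linear recurrence. They vanish on a half-line because $f$ has compact support. Hence they all vanish, and $f$ is cuspidal. Cusp forms of fixed level form a finite-dimensional space. ∎

### 2.3. Shtukas

Let $\mathrm{Bun}$ classify $\mathcal G$-bundles trivialized on $nS$. These are the torsors under the smooth congruence group scheme $\mathcal G_n$ [MRR]. Pushing out the level $2nS$ structures by $\lambda$ gives a $\mathbb G_a$-torsor $\mathcal T$ on $\mathrm{Bun}$. Modifications away from $S$ preserve $\mathcal T$.

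A shtuka is a chain of modifications $\mathcal E_0\dashrightarrow\cdots\dashrightarrow{}^\tau\mathcal E_0$. If its legs lie in $U$, it identifies $\mathcal T$ with its Frobenius pullback. The fixed points form a $k$-torsor, and $\psi$ turns this into a rank one local system $\mathcal L$.

For $W\in\mathrm{Rep}({}^LG^I)$, let $\mathcal S_W$ be the Satake sheaf, normalized to be fiberwise perverse and of weight zero. Let $\mathcal H_I(W)$ be the compactly supported direct image of $\mathcal S_W\otimes\mathcal L$ on $U^I$. This ind-constructible complex is an isotypic summand of the usual one at level $2nS$. With the appropriate sign in $\mathcal L$, we have $\mathcal H_\emptyset=\mathcal A$.

We use the following facts. The non-split case is in [VL, §12] and [Xu, §6].

* **Fusion and partial Frobenius** [VL, §4]. The complex $\mathcal H_I(W)$ is functorial in $W$, compatible with merging and permuting legs, and independent of how the modification is divided into steps. The partial Frobenius $F_i$ is pullback along the universal homeomorphism that moves the first step, carrying leg $i$, to the end of the chain.
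* **Smoothness** [Xu]. Each cohomology sheaf $\mathcal H^j_I(W)$ is a union of lisse sheaves. Its monodromy and partial Frobenii act through $\Gamma^I$.
* **Hecke operators** [VL, Prop. 6.2]. The Hecke operator at $y$ attached to $V$ is obtained by creating two legs $V,V^*$, applying $\mathrm{Frob}_y$ to the first, and annihilating them.

By [De], compactly supported cohomology in degree $j$ of a complex of weights $\le0$ has weights $\le j$. We write $\mathrm{top}$ for its quotient of weight exactly $j$. Put
$$M_I^j(W)=\mathrm{top}\,\mathcal H_I^j(W).$$
These sheaves inherit the structures above. They are geometrically semisimple by [De, 3.4.1].

## 3. A class of degree two

On the Hecke stack with one leg $x\in U$, let $\delta$ be the constant sheaf on the unit section $i$. The complex $i^!\mathcal S_{\hat{\mathfrak g}}$ has lisse cohomology. Its degrees, with multiplicity, are twice the exponents of $\hat{\mathfrak g}$ [Lu]. In particular it vanishes in degrees below $2$. Hence morphisms
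$$e:\delta\to\mathcal S_{\hat{\mathfrak g}}[2]\,(1)$$
are determined fiberwise. They are the sections of a local system on $U$ whose rank is the number of simple factors of $\hat{\mathfrak g}$.

Add a second leg $y$ carrying $W$. Convolution with $e$ gives two morphisms
$$e_W,\ e'_W:\mathcal S_{1\boxtimes W}\to\mathcal S_{\hat{\mathfrak g}\boxtimes W}[2]\,(1),$$
according as the modification at $x$ is made before or after the one at $y$. Let $(\xi_i)$ be an orthonormal basis for the Killing form, and define $\Omega_W:W\to\hat{\mathfrak g}\otimes W$ by $w\mapsto\sum\xi_i\otimes\xi_iw$.

**Lemma 3.1.** *There is an $e$, defined over $k$, such that $e'_W-e_W$ is the following composite: restrict to the divisor $x=y$, apply $\Omega_W$, and apply the Gysin map.*

*Proof.* Start with any local section $e$. Off the divisor, $e_W=e'_W$. There the two Satake sheaves also have no $\mathrm{Ext}^1$, since $i^!\mathcal S_{\hat{\mathfrak g}}$ begins in degree $2$. By local acyclicity, $!$-restriction to the divisor is $*$-restriction shifted by $-2$ and twisted by $-1$. So the stated formula holds with a unique morphism $\omega_W:W\to\hat{\mathfrak g}\otimes W$ in place of $\Omega_W$. By uniqueness, $\omega_W$ is natural in $W$ and can be computed étale locally on the curve.

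Moving the leg $x$ past $W_1$ and then past $W_2$ shows that $\omega_{W_1\otimes W_2}=\omega_{W_1}\otimes1+1\otimes\omega_{W_2}$. By Tannaka duality, $\omega$ is the action of an element of $(\hat{\mathfrak g}\otimes\hat{\mathfrak g})^{\hat G}$. Thus $e\mapsto\omega$ is a map between local systems on $U$ of equal rank. The Casimir element is a global section of the target, so it suffices to prove injectivity.

For this take the split group on $\mathbb P^1_{\bar k}$, fix $y$, and let $e\ne0$. Apply the weight functor of geometric Satake, that is, compactly supported cohomology along semi-infinite orbits. In weight zero, computed $T$-equivariantly, $e$ gives an element
$$b\in H^2(BT)\otimes\hat{\mathfrak t}=\mathrm{Hom}(X_*(T),\hat{\mathfrak t}).$$
We have $b\neq0$. Indeed, the equivariant costalk at the base point is free by parity. It therefore injects into the stalk by the localization theorem, and this map factors through the weight functor.

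With two legs, the weight functor sends $\mathcal S_{\hat{\mathfrak g}\boxtimes W}$ to a sum of constant sheaves $\hat{\mathfrak g}_\alpha\otimes W_\mu$, supported on distinct copies of $\mathbb P^1$. Consider the component $W_\mu\to\hat{\mathfrak t}\otimes W_\mu[2]$. For $e_W$ it is the equivariant weight zero class of $e$, evaluated on the trivial $T$-bundle. For $e'_W$ it is the same class evaluated on the $T$-bundle modified by $\mu$ at $y$. Their difference in $H^2(\mathbb P^1)\otimes\hat{\mathfrak t}$ is $\pm b(\mu)$ times the class of a point. So the corresponding component of $\omega_W$ is $\pm b(\mu)$, which is nonzero for suitable $W$ and $\mu$. ∎

Fix this $e$. Let $G_0^-=\ker(G_0[u^{-1}]\to G_0)$, viewed as the open cell of the affine Grassmannian with coordinate $u$. For $\gamma=1+\gamma_1u^{-1}+\cdots$ in $G_0^-$, put
$$\phi(\gamma)=\sum_{\alpha\text{ simple}}c_\alpha\,(\gamma_1)_\alpha,\qquad c_\alpha\in\bar k^\times, \tag{3.1}$$
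where $(\gamma_1)_\alpha$ is the root coordinate. This is a homomorphism. Let $\mathcal L_\phi$ be the corresponding Artin–Schreier sheaf.

**Lemma 3.2.** *The class defined by $e$ in $H^2_c(G_0^-,\mathcal S_{\hat{\mathfrak g}}\otimes\mathcal L_\phi)$ is zero.*

*Proof.* We may work in the Grassmannian of the adjoint group. Put $A=G_0^-\cap u^{-\rho^\vee}N[[u]]u^{\rho^\vee}$. This is an affine space. It maps isomorphically onto the translate by $u^{-\rho^\vee}$ of the Iwahori orbit through $u^{\rho^\vee}$. Let $\Delta$ be the extension by zero of $\mathcal L_\phi^{-1}|_A$. Up to translation and shift, it is the basic Iwahori–Whittaker sheaf.

The geometric Casselman–Shalika formula ([FGV], in the form [BG, Thm. 3.9]) says that $\Delta*\mathcal S_{V_\mu}$ is a $*$-extension from the translated orbit through $u^{\mu+\rho^\vee}$. For $\mu\neq0$ this orbit is disjoint from $A$. Hence $\Delta*e=0$ by adjunction.

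Since $A\subset G_0^-$ and $\phi$ is additive, there is an isomorphism
$$R\Gamma_c\big(G_0^-,(\Delta*\mathcal F)\otimes\mathcal L_\phi\big)\cong R\Gamma_c(A)\otimes R\Gamma_c(G_0^-,\mathcal F\otimes\mathcal L_\phi),$$
functorial in the spherical complex $\mathcal F$. Apply it to the morphism $e$. ∎

## 4. Moving a leg into the ramified places

Let $\mathrm{Hk}$ be the support of $\mathcal S_{\hat{\mathfrak g}}$ in the one-leg Hecke stack of $\mathrm{Bun}$ over $U'$. Let $Y$ be its support in $G_0^-$.

**Proposition 4.1.** *For large $n$, the correspondence $\mathrm{Hk}$ extends to a correspondence $\mathrm{Hk}'\to X'\times\mathrm{Bun}\times\mathrm{Bun}$ over $k$. The closed unit section, the sheaf $\mathcal S_{\hat{\mathfrak g}}$ (with weights $\le0$), the morphism $e$ and the isomorphism $\mathcal T_{\mathcal E_0}\cong\mathcal T_{\mathcal E_1}$ all extend to it. Over a geometric point of $S'$:*

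* *the fiber is $\mathrm{Bun}\times Y$, and both maps to $\mathrm{Bun}$ are the projection;*
* *the sheaf and $e$ are pulled back from $Y$;*
* *the isomorphism of torsors is translation by a function $\phi$ of the form (3.1).*

*Proof.* Fix $v'\in S'$ above $v$. Let $\mathcal O'$ be its complete local ring and $x\in\mathcal O'$ the value of $\varpi$ at the leg. Then $z=\varpi-x$ is a coordinate centered at the leg. Choose a splitting $\theta:G_{K'}\cong (G_0)_{K'}$ respecting $B$ and $T$. Adjust it by the adjoint torus so that the simple root coefficients of $d\chi$ are units of $\mathcal O'$.

By Hensel's lemma, there is $r\ge2$ such that Taylor expansion at the leg maps $\mathcal O'$ into $\mathcal O'[[s]]$, where $s=z/x^r$. In this ring $\varpi$ is $x$ times a unit. Below, $O(m)$ means divisible by $x^{m-c}$ for a constant $c$ independent of $n$. The constant absorbs $r$ and the denominators of $\theta^{\pm1}$.

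*Step 1: the model.* Use $\theta$ and the rescaled coordinate
$$u=z/x^{2n}$$
to identify the Grassmannian of $G$, on a punctured neighborhood of $v'$, with the constant Grassmannian of $G_0$. Extend the support of $\mathcal S_{\hat{\mathfrak g}}$ across $v'$ as a constant family, and remove the complement of $Y$ from the special fiber. Doing this at each $v'$ gives a scheme $\mathrm{Gr}'\to X'$.

Let $R$ be flat over $\mathcal O'$ and $h\in\mathcal G_n(R[[z]])$. Then $\theta(h)$ lies in $G_0(R[[s]])\subset G_0(R[[u]])$ and equals $1+O(n)$. So the jet group of $\mathcal G_n$ acts on $\mathrm{Gr}'$, and acts trivially on its special fibers.

Let $\mathrm{Hk}'$ be the associated $\mathrm{Gr}'$-fibration over $\mathrm{Bun}$. The Satake sheaf extends as a constant family. So does $e$, because it is a section of a lisse sheaf.

*Step 2: the second bundle.* We show that the generic identification extends to a map $\mathrm{Gr}'\to\mathrm{Gr}_{\mathcal G_n}$ sending the special fiber to the base point. Such a map is equivariant by density, so it defines the second map to $\mathrm{Bun}$. By faithfully flat descent we may check this after completing along the special fiber. So let $R$ be flat and $x$-adically complete, let $\gamma\in Y(R)$, and put $g=\theta^{-1}(\gamma)$.

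Choose étale coordinates $t=(t_1,\dots,t_d)$ along the identity section of $\mathcal G_{\mathcal O_v}$, and view them as $\mathrm{Lie}\,\mathcal G$-valued. Then $t'=t/\varpi^n$ are such coordinates on $\mathcal G_n$. Since $u^{-1}=x^{2n-r}s^{-1}$, we have $g\in\mathcal G_n(R((s)))$ and
$$t(g)=\frac{x^{2n}}z\,d\theta^{-1}(\gamma_1)+O(4n),\qquad t'(g)=O(n). \tag{4.1}$$

In the coordinates $t'$, the group law is addition plus integral terms of higher order. Successive approximation in the $x$-adic completion of $R((s))$ therefore gives $g=g_-h$, where $h\in\mathcal G_n(R[[s]])$ and $t'(g_-)$ involves only negative powers of $s$. Moreover
$$t'(g_-)=\big(\text{polar part of }t'(g)\big)+O(2n). \tag{4.2}$$

Since $g_-=gh^{-1}$, every coordinate of $g_-$ has a pole of finite order. In particular $t'(g_-)\in xR[z^{-1}]^d$. Any function on $\mathcal G_n$, evaluated at $g_-$, is a power series in $t'(g_-)$ with coefficients in $\mathcal O_v$. So its Laurent coefficients in $z$ lie in $R$. Hence $g_-\in\mathcal G_n(R((z)))$ and $g_-\equiv1\pmod x$. Over $R[1/x]$, the elements $g_-$ and $g$ define the same point of the Grassmannian. This proves the claim.

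*Step 3: the torsor.* Trivialize $\mathcal E_0$ over $R[[z]]=R[[\varpi]]$. Then $g_-$ trivializes $\mathcal E_1$, and the two trivializations agree modulo $x$. Over $R[1/x]$, the isomorphism $\mathcal T_{\mathcal E_0}\cong\mathcal T_{\mathcal E_1}$ is translation by $\pm\mathrm{Res}_{\varpi=0}\,\eta$, where
$$\eta=d\chi(t'(g_-))\,\varpi^{-n}d\varpi\ \in\ xR[[\varpi]][(\varpi z)^{-1}]\,d\varpi .$$
By Weierstrass division, the sum of the residues of $\eta$ at $\varpi=0$ and at $z=0$ lies in $xR$. By (4.2) and (4.1),
$$\mathrm{Res}_{z=0}\,\eta=\mathrm{Res}_{z=0}\big(d\chi(t(g))\,\varpi^{-2n}dz\big)+O(n)=d\chi(d\theta^{-1}\gamma_1)\big|_{z=0}+O(n).$$
So the translation is integral. By the choice of $\theta$, its reduction has the form (3.1). ∎

From now on $n$ is large enough for Lemma 2.2 and Proposition 4.1.

## 5. Integrating over the curve

Fix a set of legs $J$ and $W\in\mathrm{Rep}({}^LG^J)$. Write $\mathcal H=\mathcal H_J(W)$ and $M^j=M^j_J(W)$. A subscript $+$ indicates an additional leg $x$ carrying $\hat{\mathfrak g}$. Cohomology of $\bar U'$ is always taken in this variable. It gives ind-lisse sheaves on $U^J$, because every irreducible geometric constituent of $\mathcal H^j_+$ is an external tensor product.

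Consider shtukas with a first step in $\mathrm{Hk}'$, followed by the legs $J$. By Proposition 4.1, the sheaf $\mathcal L$ extends to this stack. Let $\mathcal K$ be the resulting compactly supported direct image on $U^J$. It has weights $\le0$. Over $\bar k$ there is a triangle
$$R\Gamma_c(\bar U',\mathcal H_+)\to\mathcal K\to\bigoplus_{S'(\bar k)}\mathcal H\otimes R\Gamma_c(Y,\mathcal S_{\hat{\mathfrak g}}\otimes\mathcal L_\phi). \tag{5.1}$$

Since $X'$ is proper, $e$ gives a morphism
$$\mathcal H\to\mathcal H\otimes R\Gamma(\bar X')\to\mathcal K[2]\,(1). \tag{5.2}$$
Its composite with the second arrow of (5.1) is zero by Lemma 3.2. So over $\bar k$ it lifts to a morphism $\tilde D:\mathcal H\to R\Gamma_c(\bar U',\mathcal H_+)[2]\,(1)$.

In degree $j+1$, the third term of (5.1) has weights $\le j+1$. Hence
$$\mathrm{top}\,H_c^{j+2}(\bar U',\mathcal H_+)\to\mathrm{top}\,H^{j+2}(\mathcal K)\quad\text{is injective} \tag{5.3}$$
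on every stalk. It follows that $\tilde D$ induces a map
$$D:M^j\to\mathrm{top}\,H^{j+2}_c(\bar U',\mathcal H_+)(1),$$
which is characterized by (5.2) and is independent of the lift. It is natural in $W$, compatible with fusion, and commutes with geometric monodromy on the legs $J$.

If $W=W_1\boxtimes W_2$, with a distinguished leg $1$ carrying $W_1$, define $D'$ in the same way but with the new step placed directly after leg $1$. Near $S'$ the leg $x$ is disjoint from the others, so the two orderings give the same stack there. Thus $\mathcal K$ is the same for $D$ and $D'$.

A lisse sheaf on the affine curve $\bar U'$ has no $H^0_c$. The Leray sequence and the weight bounds of [De] therefore give an exact sequence
$$0\to H^2_c(\bar U',M_+^j)\to\mathrm{top}\,H_c^{j+2}(\bar U',\mathcal H_+)\to H^1_!(\bar U',M_+^{j+1}), \tag{5.4}$$
where $H^1_!$ is the image of $H^1_c$ in $H^1$. Let
$$\partial:M^j\to H^1_!(\bar U',M^{j+1}_+)(1)$$
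be the composite of $D$ with the last arrow.

**Proposition 5.1.**

1. *$D'-D$ is $\Omega_{W_1}$ followed by the Gysin map at the points of $\bar U'$ above leg $1$. In particular it takes values in the first term of (5.4).*
2. *$F_1D=D'F_1$.*
3. *If $J=\{1\}$, then $F_xD'=D$.*
4. *The composite $\partial\circ\partial$ is invariant under exchanging the two new legs.*

*Proof.* (1) The two morphisms built from $e$ agree wherever $x$ is disjoint from leg $1$, including over $S'$. Their difference is thus a Gysin morphism, and Lemma 3.1 identifies it. Pull back to shtukas and use (5.3).

(2), (3) The correspondence $\mathrm{Hk}'$ and the data on it are defined over $k$, so partial Frobenius maps exist for our stacks. The one for leg $1$ changes the order of the steps from $(1,x,J\setminus1)$ to $(x,J\setminus1,1)$. The one for $x$ changes $(x,1)$ to $(1,x)$. Both preserve the sheaves and $e$. Now use (5.3).

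(4) Fix the legs $J$ at a geometric point, take $m\in M^j$, and call the new legs $a$ and $b$. Since $\tilde D$ is a morphism of complexes, it also acts after taking cohomology in one of the old variables. We obtain classes $D_aD_bm$, $D_bD_am$ and $D_b'D_am$ in $\mathrm{top}\,H^{j+4}_c(\bar U'\times\bar U',\mathcal H_{++})(2)$.

Consider the stack with two steps in $\mathrm{Hk}'$, in the order $(a,b,J)$. As in (5.3), the group above injects into the top weight cohomology of this stack. There $D_aD_bm$ and $D'_bD_am$ both become the image of $m$ under $e\boxtimes e$. So they are equal. By the identity of morphisms proved in (1), $D_aD_bm-D_bD_am$ is therefore a Gysin class from the curve $U'\times_UU'$.

Apply the edge map to $H_c^2(\bar U'\times\bar U',\mathcal H^{j+2}_{++})$. A class of degree $j+2$ on that curve comes from the truncation $\tau_{\le j+1}\mathcal H_{++}$, again because $H_c^0=0$. So does its Gysin image, which the edge map therefore kills. Passing to $M_{++}^{j+2}$ and to top weight gives $\partial_a\partial_bm=\partial_b\partial_am$. ∎

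## 6. The connection

We use Drinfeld's construction, as in [LZ]. Put all legs at one geometric point of $U$. The stalk of $\bigoplus_jM^j_I(W)$ is an additive functor of the restriction of $W$ to the diagonal $\hat G$. So it equals $(\mathbf M\otimes W)^{\hat G}$ for a graded algebraic representation $\mathbf M$ of $\hat G$.

An element $\gamma\in\Gamma$, acting on a leg carrying $V$, defines an endomorphism of $\mathbf M\otimes V$. View it as a matrix with entries in $\mathrm{End}(\mathbf M)$. All these entries commute, because the actions on different legs commute. By fusion the matrices are compatible with tensor products. Thus $\mathbf M$ is a $\hat G$-equivariant quasi-coherent sheaf on the affine scheme of homomorphisms $\Gamma\to{}^LG$ over $\mathrm{Gal}(K'/K)$.

The action of $\Gamma_0$ on $\mathbf M\otimes V$ is locally finite and semisimple. On the submodule generated by one element of $\mathbf M$, it therefore factors through a reductive algebraic group. The scheme of homomorphisms from a reductive group to ${}^LG$ is a disjoint union of reduced closed $\hat G$-orbits, since the $H^1$ governing deformations vanishes. Taking fibers at one point $\rho:\Gamma_0\to{}^LG$ of each orbit gives
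$$M^j_I(W)=\bigoplus_\rho\,(M^j_\rho\otimes W)^{C_\rho}.$$
Here $C_\rho$ is the centralizer of $\rho$ in $\hat G$, and $\Gamma_0^I$ acts on $W$ through $\rho$. Each $\rho$ that occurs is continuous, since its constituents occur in lisse sheaves.

Fix $\rho$. Write $C=C_\rho$ and $\mathfrak c=\mathrm{Lie}\,C$. Choose $\Phi\in\Gamma$ lifting geometric Frobenius, and normalize the degree by $\deg\Phi=1$. Let $P$ be the variety of extensions of $\rho$ to $\Gamma$, each recorded by its value $g$ at $\Phi$. If nonempty, $P$ is a $C$-torsor under left multiplication.

Then $M_\rho$ is an $\mathcal O(P)$-module, equivariant for conjugation by $C$. The Hecke operators act on $(M_\rho^0)^C\subset\mathcal A$ through the Frobenius trace functions in $\mathcal O(P)^C$.

The map $\partial$ commutes with $\Gamma_0$ on each leg. So it is given by a $C$-map
$$M^j_\rho\to M^{j+1}_\rho\otimes H^1_!(\bar U',\hat{\mathfrak g}_\rho).$$
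Let $\partial_1,\dots,\partial_b$ be its components in a basis of this finite-dimensional cohomology group. Let $M_{\rho,\partial}$ be their common kernel.

**Proposition 6.1.**

1. *The $\partial_i$ are $\mathcal O(P)$-linear and anticommute.*
2. *There is a $C$-equivariant map $\nabla:M^j_{\rho,\partial}\to M^j_\rho\otimes_{\mathcal O(P)}\Omega^1_P$ satisfying the Leibniz rule.*
3. *Each $\xi\in\mathfrak c$ acts on $M_{\rho,\partial}$ as $\nabla$ along the vector field $g\mapsto g\xi-\xi g$.*

*Proof.* (1) By Proposition 5.1(1) and (2), $\partial$ commutes with $\Phi$ on each leg. This is $\mathcal O(P)$-linearity. Exchanging two legs acts on $H^1_!\otimes H^1_!$ with the Koszul sign, so Proposition 5.1(4) says that the $\partial_i$ anticommute.

(2) On $\ker\partial$, the map $D$ takes values in $H^2_c(\bar U',M^j_+)(1)$. Compose it with the trace to $\bar U$, divided by $[K':K]$. The target $H^2_c(\bar U,M^j_+)(1)$ is the space of $\Gamma_0$-coinvariants for the leg $x$. The Killing form identifies the coinvariants of $\hat{\mathfrak g}$ with $\mathfrak c^*$. So we obtain operators
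$$\nabla_\xi:M^j_{\rho,\partial}\to M^j_\rho\qquad(\xi\in\mathfrak c),$$
depending $C$-equivariantly on $\xi$.

By Proposition 5.1(1), the operator obtained from $D'$ is $\nabla_\xi+\xi_{W_1}$. So Proposition 5.1(2) reads $g\nabla_\xi=(\nabla_\xi+\xi)g$ on $M_{\rho,\partial}\otimes W_1$. That is,
$$[\nabla_\xi,g]=-\xi g.$$
The matrix entries of $g$ generate $\mathcal O(P)$, and the vector fields $-\xi g$ trivialize the tangent bundle of $P$. This proves (2).

(3) The operator $F_x$ acts on the coinvariants by $\mathrm{Ad}(g)$. So Proposition 5.1(3) gives $\nabla_\xi+\xi_W=\nabla_{\mathrm{Ad}(g)\xi}$ on $(M_{\rho,\partial}\otimes W)^C$. There $\xi_W$ is the negative of the action of $\xi$ on $M_\rho$. Since $W$ is arbitrary, $\xi$ acts on $M_{\rho,\partial}$ as $\nabla_{\xi-\mathrm{Ad}(g)\xi}$. The corresponding vector field is $g\xi-\xi g$. ∎

## 7. Ellipticity

The next lemma is a form of Harish-Chandra's argument about invariant distributions supported on the nilpotent cone. It does not require the connection to be flat.

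**Lemma 7.1.** *Let $Z$ be a reductive group with Lie algebra $\mathfrak z\ne0$. Let $\mathcal V$ be a $Z$-equivariant $\mathcal O(\mathfrak z)$-module, supported on the nilpotent cone, with an equivariant connection $\nabla$. Suppose that $\mathfrak z$ acts by $\nabla$ along the vector fields of the adjoint action. If $\mathcal V^Z$ is finite-dimensional, then it is zero.*

*Proof.* Let $a_1,\dots,a_d$ be orthonormal coordinates for an invariant nondegenerate quadratic form on $\mathfrak z$. The operators $\sum a_i^2$, $\sum\nabla_i^2$ and $E=\sum a_i\nabla_i$ preserve $\mathcal V^Z$, and
$$\Big[\sum\nabla_i^2,\ \sum a_i^2\Big]=4E+2d.$$
So if $\mathcal V^Z\neq0$, the eigenvalues of $E$ on it have average $-d/2$. We show that each eigenvalue $\epsilon$ is a rational number less than $-d/2$.

Let $m$ be an eigenvector. Choose $\nu$ in an orbit that is open in the support of $m$, and extend it to an $\mathfrak{sl}_2$-triple $(\nu,h,\nu^-)$, possibly zero. The map $Z\times(\nu+\mathfrak z^{\nu^-})\to\mathfrak z$ is smooth. Hence the restriction $m'$ of $m$ to the slice $\nu+\mathfrak z^{\nu^-}$, localized at $\nu$, is nonzero and supported at $\nu$.

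The vector field $a\mapsto a-\frac12[h,a]$ is tangent to the slice. In suitable linear coordinates it equals
$$v=\sum_i w_it_i\,\frac{\partial}{\partial t_i},\qquad w_i=1+\frac{n_i}2,$$
where the $n_i$ are the highest weights of $\mathfrak{sl}_2$ on $\mathfrak z$. Since $m$ is invariant, $\nabla_vm'=\epsilon m'$.

Choose a monomial $t^\alpha$ such that $m''=t^\alpha m'$ is nonzero and killed by every $t_i$. The Leibniz rule gives both
$$\nabla_vm''=\Big(\epsilon+\sum\alpha_iw_i\Big)m''\quad\text{and}\quad\nabla_vm''=-\Big(\sum w_i\Big)m''.$$
Therefore $\epsilon\le-\sum w_i<-\frac12\sum(n_i+1)=-d/2$. ∎

**Proof of Theorem 2.1.**

*Step 1: the parameter.* By Lemmas 2.2 and 2.3, the Hecke eigenspace of $\pi$ in $\mathcal A=\bigoplus_\rho(M_\rho^0)^{C_\rho}$ is nonzero and finite-dimensional. So for some $\rho$ it contains a vector $f\ne0$ in $(M^0_\rho)^C$ that is killed by a maximal ideal $\mathfrak m$ of $\mathcal O(P)^C$.

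Let $\sigma\in P$ lie in the closed orbit defined by $\mathfrak m$. Its $\hat G$-orbit is then closed, so $\sigma$ is semisimple by Richardson's theorem. Its Frobenius traces are the Hecke eigenvalues of $\pi$. Let $Z$ be its centralizer in $\hat G$. We must show that $\mathfrak z=0$.

*Step 2: the slice.* Replace $M_\rho$ and $M_{\rho,\partial}$ by their submodules of $\mathfrak m$-power torsion elements. Linearity and the Leibniz rule show that the $\partial_i$ and $\nabla$ preserve this condition.

Since $\sigma$ is semisimple, $\mathfrak c=\mathfrak z\oplus(1-\mathrm{Ad}\,\sigma(\Phi))\mathfrak c$. So $Z^\circ\sigma(\Phi)$ is a transversal slice to the orbit of $\sigma$ in $P$. By Luna's slice theorem, the formal neighborhood of the zero locus of $\mathfrak m$ is $C\times^Z\widehat{\mathcal N}$. Here $\widehat{\mathcal N}$ is the formal neighborhood of the nilpotent cone in $\mathfrak z$, embedded by $a\mapsto\exp(a)\sigma(\Phi)$.

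Restriction to $\widehat{\mathcal N}$ is thus an equivalence on equivariant modules, and takes $C$-invariants to $Z$-invariants. We obtain $Z$-equivariant $\mathcal O(\mathfrak z)$-modules $\mathcal V_\partial^j\subset\mathcal V^j$, supported on the nilpotent cone. The $\partial_i$ and $\nabla$ restrict to them and retain the properties in Proposition 6.1.

*Step 3: $\partial$ vanishes in degree zero.* By [LL, Thm. VII.6], every irreducible lisse Weil sheaf on $U$ is pure of some real weight. The weight gradings of the representations $W\circ\sigma$ are compatible with tensor products. So they are given by an element $h\in\hat{\mathfrak g}$. This element commutes with $\sigma$ and with $Z$. Hence it is central in $\mathfrak z$, and its vector field on the slice is zero. By Proposition 6.1(3), $h$ acts by zero on $\mathcal V_\partial^j$.

Suppose $\mathcal V^j_\partial\neq0$, and choose $W$ with $(\mathcal V^j_\partial\otimes W)^Z\ne0$. This space lies in $\mathcal V^j_\partial\otimes W^h$. An element $\gamma\in\Gamma$ acts on it by $\exp(\deg(\gamma)a)\sigma(\gamma)$, with $a$ locally nilpotent. So it has weight $0$. But it is a subrepresentation of $M^j_{\{1\}}(W)$, which is pure of weight $j$. Hence $j=0$.

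The finitely many $\partial_i$ anticommute and raise degree. Applying them repeatedly, we can carry any nonzero element of $\mathcal V^j$ to a nonzero element of $\mathcal V_\partial^{j'}$ with $j'\ge j$. Therefore $\mathcal V^j=0$ for $j>0$, and $\mathcal V^0_\partial=\mathcal V^0$.

*Step 4: conclusion.* Now $\mathcal V^0$ carries a connection as in Lemma 7.1. The space $(\mathcal V^0)^Z$ consists of functions in $\mathcal A$ killed by powers of $\mathfrak m$. These are Hecke-finite, so the space is finite-dimensional by Lemma 2.3. It contains $f\neq0$. By Lemma 7.1, $\mathfrak z=0$. ∎

## 8. Temperedness

We return to the setting of Theorem A. Let $\sigma$ be a parameter of $\pi$. The weight grading of $\hat{\mathfrak g}_{\rm der}$ is given by a $\sigma$-invariant element, which is zero by part (1). The center of $\hat{\mathfrak g}$ has finite monodromy. So $\mathrm{Ad}\circ\sigma$ is pure of weight zero. Hence the Satake parameters of $\pi$ are bounded modulo the center, and every unramified $\pi_v$ is tempered.

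At any other place $v$, the representation $\pi_v$ is generic. We use three known results, which are needed only here.

* **(a)** Irreducible representations of reductive groups over $K_v$ have semisimple Weil parameters. These are compatible with twists, central characters, parabolic induction and the global parameters [GeL].
* **(b)** The parameter of a tempered representation extends to a tempered Weil–Deligne parameter [GHS, Thm. 1.2].
* **(c)** Let $\tau$ be an irreducible generic representation of a Levi subgroup, and write $\hat{\mathfrak g}=\hat{\mathfrak n}^-\oplus\hat{\mathfrak m}\oplus\hat{\mathfrak n}$ for the dual parabolic decomposition. Up to a nowhere vanishing holomorphic function of the unramified twist $\nu$, Shahidi's local coefficient of $\tau_\nu$ equals $L(1,\hat{\mathfrak n}^-)/L(0,\hat{\mathfrak n})$. The ratio may be computed from any Weil–Deligne extension of the parameter of $\tau_\nu$.

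Statement (c) is the equality of Langlands–Shahidi and Galois $\gamma$-factors. It holds for supercuspidal $\tau$ by [GaL, §5] and (a), and in general by multiplicativity [Lo1].

Write $\pi_v$ as the Langlands quotient of the representation induced from $\tau_\nu$, with $\tau$ tempered and $\nu$ strictly dominant. By Rodier's heredity theorem, $\tau$ is generic. Let $(\varphi,N)$ be the twist by $\nu$ of the parameter in (b). Then $\hat{\mathfrak m}$ is pure of weight zero. The representation $\hat{\mathfrak n}$ is a sum of pure representations of weight zero twisted by positive powers of $|\cdot|$. In particular $L(0,\hat{\mathfrak n})$, $L(1,\hat{\mathfrak n})$ and $L(1,\hat{\mathfrak m})$ are finite and nonzero.

The long intertwining operator is holomorphic at $\nu$, and its image $\pi_v$ is generic. So it acts nontrivially on Whittaker functionals, which means that the local coefficient is finite. By (c), $L(1,\hat{\mathfrak n}^-)$ is finite. Thus the adjoint $L$-factor of $(\varphi,N)$ is regular at $s=1$.

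This regularity says that $\mathrm{ad}\,N$ is injective on the $q_v$-eigenspace of geometric Frobenius in the inertia invariants of $\hat{\mathfrak g}$. Dually, $[N,\hat{\mathfrak g}^{\varphi}]$ is the whole $q_v^{-1}$-eigenspace. So $N$ lies in the unique open orbit of the centralizer of $\varphi$ on that eigenspace.

By (a), the restriction of $\sigma$ to $v$ gives a Frobenius-semisimple pair $(\varphi,N')$ with the same $\varphi$. Its adjoint representation is pure of weight zero by [De, 1.8.4]. So its adjoint $L$-factor is also regular at $1$, and $N'$ lies in the same open orbit. Hence $\hat{\mathfrak g}$ is pure of weight zero for $(\varphi,N)$, and so is its summand $\hat{\mathfrak n}$. By the description of $\hat{\mathfrak n}$ above, this forces $\hat{\mathfrak n}=0$.

So $\pi_v$ is a twist of a tempered representation. Its central character is unitary, so it is tempered. This completes the proof of Theorem A. ∎

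*Proof of Corollary B.* The local system $\hat{\mathfrak g}_{\rm der}$ is semisimple, pure of weight zero, and has no invariants. So Frobenius has no eigenvalue $q$ on its $H^1_c$ or $H^2_c$. Grothendieck's trace formula gives the first claim.

If $\pi$ were CAP, then by Chebotarev's theorem this local system would also come from a parameter of a proper Levi subgroup. Such a parameter has nonzero invariants in $\hat{\mathfrak g}_{\rm der}$, a contradiction. ∎
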